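\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}
\newtheorem{example}[lemma]{Example}

\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RP}{\mathbb{RP}^3}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\de}{\partial}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}

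\title[Lens spaces in the boundary of a definite 4-manifold]{Counting lens spaces in the boundary of a definite 4-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth definite 4-manifold with trivial first homology, whose boundary consists of $n$ lens spaces, satisfies $n\le 2b_2+h_1$, where $h_1$ is its least number of 1-handles.
This bound is sharp in every rank, and it implies Koll\'ar's smooth Bogomolov--Miyaoka--Yau conjecture for manifolds with lens space boundary and at most one 1-handle.
The proof extends the Casson--Gordon ribbon inequality to line bundles that are not flat.
We give applications to embeddings of rational balls in $\CP$, to surgeries on links, and to Seifert fibred spaces.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

How many singular points can a smooth 4-dimensional orbifold with small homology have?
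For rational homology projective planes in algebraic geometry, the number is controlled by the orbifold Bogomolov--Miyaoka--Yau inequality.
Koll\'ar~\cite{Kollar} conjectured that this is a fact of differential topology: a compact, simply-connected 4-manifold with $b_2=1$ and spherical boundary components $Y_1,\dots,Y_n$ should satisfy
\begin{equation}\label{eq:Kollar}
\sum_{i=1}^n\Big(1-\frac1{|\pi_1(Y_i)|}\Big)\le 3.
\end{equation}
This conjecture is the motivation for the work of Golla and Owens~\cite{GO}, who construct many triples of disjoint rational homology balls with lens space boundary in $\CP$.

Here we bound the number of lens spaces in the boundary of a definite 4-manifold of \emph{any} rank.
We write $h_1(M)$ for the least number of 1-handles in a handle decomposition of $M$.

\begin{mainthm}\label{thm:count}
Let $M$ be a definite $4$-manifold with $H_1(M)=0$ whose boundary is a disjoint union of $n$ lens spaces. Then
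\[
n\le 2b_2(M)+h_1(M).
\]
For all $b\ge1$ and $0\le h\le b$, equality is attained by a simply-connected $M$ with $b_2(M)=b$ and $h_1(M)=h$.
\end{mainthm}

There is no restriction on the number of 2- or 3-handles.
In rank one we obtain the following case of Koll\'ar's conjecture.

\begin{maincor}\label{cor:Kollar}
If $M$ is as in Theorem~\ref{thm:count}, with $b_2(M)=1$ and $h_1(M)\le1$, then $n\le3$, and so~\eqref{eq:Kollar} holds.
If $n$ rational homology balls with lens space boundary are disjointly embedded in a homology $\CP$, then their exterior needs at least $n-2$ handles of index $1$.
\end{maincor}

The exteriors of all the embeddings in~\cite[Section~6]{GO} have $h_1\le 1$.
Theorem~\ref{thm:count} also has consequences for Dehn surgery, where the handles are given in advance.

\begin{maincor}\label{cor:links}
If integral surgery on a $b$-component link in $S^3$ with definite linking matrix is a connected sum of $n$ lens spaces, then $n\le 2b$.
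\end{maincor}

\begin{maincor}\label{cor:Seifert}
Let $Y$ be a Seifert fibred rational homology sphere with base $S^2$ and $n$ singular fibres, oriented as the boundary of its negative definite star-shaped plumbing.
If $Y$ bounds a positive definite $4$-manifold $W$ with $H_1(W)=0$, then
\[
n\le 2b_2(W)+h_1(W)+2.
\]
In particular, if $Y$ is a positive integral surgery on a knot in $S^3$, then $n\le4$.
\end{maincor}

The bounds $2b$ and $4$ are both attained; see Section~\ref{s:data}.

Our main tool is a new obstruction.
To a spherical 3-manifold $Y$ and a character $\phi$ of $\pi_1(Y)$ we associate a rational number $\delta(Y,\phi)$ in Section~\ref{s:delta}.
It vanishes if $\phi$ is trivial, and otherwise $2\delta(Y,\phi)-1$ is the Casson--Gordon signature, up to sign conventions.
A complex line bundle on $Y$ is determined by such a character.

\begin{mainthm}\label{thm:CG}
Let $M$ be a positive definite $4$-manifold with $b_1(M)=0$ and $\de M=-(Y_1\sqcup\dots\sqcup Y_n)$, with each $Y_i$ spherical.
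Let $L$ be any complex line bundle on $M$, and let $\phi_i$ be the character of $L|_{Y_i}$. Then
\[
\sum_{i=1}^n\delta(Y_i,\phi_i)-c_1(L)^2\le b_2(M)+h_1(M).
\]
\end{mainthm}

When $c_1(L)$ is torsion, this is a Morse inequality for twisted homology, as used by Casson and Gordon~\cite{CG} to obstruct ribbon discs.
That case is of no use for Koll\'ar's problem, since a manifold with $H_1=0$ has no nontrivial flat line bundles.
For general $L$ there is no twisted homology, and we replace it with a nonlinear elliptic system.
Theorem~\ref{thm:count} then follows from a combinatorial argument in the diagonal lattice, which always finds a bundle for which the left-hand side above is at least $n-b_2(M)$.

We stress what is \emph{not} proved here.
We do not settle Koll\'ar's conjecture in general: Theorem~\ref{thm:count} allows counterexamples with two or more 1-handles, and it does not treat boundary components with non-cyclic fundamental group.

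\subsection*{History and motivation}
Koll\'ar's conjecture generalises the question of Montgomery and Yang~\cite{MY} on the number of exceptional orbits of a pseudofree circle action on $S^5$.
Fintushel and Stern~\cite{FS} studied that question using instantons on orbifolds.
For $b_2=1$, our lower bound in Proposition~\ref{prop:lower} is a lattice-theoretic counterpart of their obstruction.
The algebraic version of the problem was recently solved by Jo, Park, and Park~\cite{JPP2}, using the canonical class together with Donaldson's theorem~\cite{Don}.

In the smooth category, the obstructions in~\cite{Owens,JPP1,Carfora} come from Donaldson's theorem, linking forms, and Floer-theoretic correction terms.
Donaldson's theorem does not rule out four boundary components in rank one, as we recall in Example~\ref{ex:Sylvester}.
The case $b=1$ of Corollary~\ref{cor:links} follows from Howie's proof of the Scott--Wiegold conjecture~\cite{Howie}.
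Instanton obstructions to bounding a Mazur manifold, which has a single 1-handle, are given in~\cite{DLMS}.

The system that we use is a form of the Kapustin--Witten equations~\cite{KW} for the real group $SU(1,1)$.
It may also be read as a Seiberg--Witten system with two spinors on the manifold with its orientation reversed.
Such systems are not compact in general~\cite{Taubes,HW}.
We restore compactness by deforming one of the equations with a Morse function, following Witten~\cite{Witten}, and by imposing one linear condition at each critical point of index one.
The passage from compactness to an index inequality follows Furuta~\cite{Furuta} and Bauer--Furuta~\cite{BF}.
On K\"ahler surfaces, Nguyen and Thakar~\cite{NT} apply Furuta's method to equations with several spinors.

\subsection*{Notation and conventions}
All 4-manifolds are smooth, compact, connected, and oriented, and homology has integer coefficients.
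A manifold with $b_2=0$ counts as positive definite.
Lens spaces have nontrivial finite fundamental group, and $L(p,q)$ is the oriented link of the singularity $\frac1p(1,q)$.
We write $[a_1,\dots,a_\ell]$ for a Hirzebruch--Jung continued fraction with all $a_t\ge2$.
Squares of cohomology classes on manifolds with spherical boundary are computed over $\Q$.
The Laplacian $\Delta$ on functions is $\sum_j\de_j^2$ in Euclidean coordinates.

\subsection*{Organisation of the paper}
In Section~\ref{s:delta} we define $\delta$ and estimate it for lens spaces.
Section~\ref{s:lattice} contains the lattice argument, and Section~\ref{s:gauge} the gauge theory.
In Section~\ref{s:proofs} we prove the results stated above.
In Section~\ref{s:data} we give examples and compare with the data in~\cite{GO}.

\section{The correction term $\delta$}\label{s:delta}

Let $\Gamma\subset SO(4)$ be a finite group acting freely on $S^3$, and orient $Y=S^3/\Gamma$ as the boundary of $B^4/\Gamma$.
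Write $\alpha_g,\beta_g$ for the rotation angles of $g\in\Gamma$ in an oriented splitting $\R^4=\R^2\oplus\R^2$.

\begin{defn}
For a character $\phi\colon\Gamma\to U(1)$, let
\[
\delta(Y,\phi)=\frac1{4|\Gamma|}\sum_{g\ne1}|1-\phi(g)|^2\Big(1-\cot\frac{\alpha_g}2\cot\frac{\beta_g}2\Big).
\]
For $M$ and $L$ as in Theorem~\ref{thm:CG}, the \emph{excess} of $L$ is
\[
E(L)=\sum_i\delta(Y_i,\phi_i)-c_1(L)^2.
\]
\end{defn}

Reversing the orientation changes the sign of the product of cotangents, so
\begin{equation}\label{eq:reverse}
\delta(Y,\phi)+\delta(-Y,\phi)=1\qquad\text{if $\phi$ is nontrivial.}
\end{equation}

Coning off the boundary of $M$ gives a closed orbifold $X$, with the same $b_1$ and the same rational intersection form.
Each $L|_{Y_i}$ is associated to a character, so $L$ extends to an orbifold line bundle on $X$.
A metric on $X$ and a unitary connection $A$ on $L$ define an elliptic operator
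\[
d_A^*\oplus d_A^+\colon\Omega^1(L)\to\Omega^0(L)\oplus\Omega^+(L),
\]
whose complex index we denote by $\ind(L)$.

\begin{lemma}\label{lem:index}
We have $\ind(L)=E(L)-1-b_2(M)$.
\end{lemma}

\begin{proof}
For the trivial bundle, Hodge theory gives the index $b_1-b_0-b^+=-1-b_2(M)$.
We compare the two indices using Kawasaki's theorem~\cite{Kaw81}.
The integral terms differ by $-2\,\mathrm{ch}_2(L)=-c_1(L)^2$.
A singular point contributes $|\Gamma|^{-1}\sum_{g\ne1}\phi(g)\tau(g)$, where
\[
\tau(g)=\frac{\tr(g|\Lambda^1)-1-\tr(g|\Lambda^+)}{\det(1-g)}=\frac12\Big(\cot\frac{\alpha_g}2\cot\frac{\beta_g}2-1\Big).
\]
Since $\tau(g)=\tau(g^{-1})$ and $\re\phi(g)-1=-\frac12|1-\phi(g)|^2$, the local terms differ by $\delta(Y,\phi)$.
\end{proof}

Now suppose that $-Y=L(p,q)$, with $p/q=[a_1,\dots,a_\ell]$.
Then $Y$ bounds a positive definite linear plumbing $P$.
Its spheres give a basis $\beta_1,\dots,\beta_\ell$ of $H_2(P)$ with $\beta_t^2=a_t$, with $\beta_t\cdot\beta_{t+1}=-1$, and with all other products zero.
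We call such a sequence of vectors a \emph{chain}.
Every nonzero vector in the lattice spanned by a chain has square at least 2.

We identify $w\in H^2(P)$ with the vector $(w_1,\dots,w_\ell)\in\Z^\ell$ of its values on the $\beta_t$, and write $\phi_w$ for the character of $w|_Y$. Set
\[
\nu(w)=|w_1|+\dots+|w_\ell|-\mathrm{sc}(w),
\]
where $\mathrm{sc}(w)$ is the number of sign changes in the sequence obtained from $w$ by deleting its zeros.

\begin{lemma}\label{lem:nu}
For every $w\in H^2(P)$ we have $\delta(Y,\phi_w)+w^2\ge\nu(w)$.
\end{lemma}

\begin{proof}
We may assume that $w\ne0$.
We use the local Euler characteristic of a line bundle on a resolution, as in~\cite{Wahl}.
Let $S$ be a projective toric surface whose only singular point has type $\frac1p(1,q)$, and let $\pi\colon\widetilde S\to S$ be its minimal resolution.
The exceptional curve $C=C_1\cup\dots\cup C_\ell$ has neighbourhood $-P$.
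Using torus-invariant divisors, choose a line bundle $\cL$ on $\widetilde S$ of degree $w_t$ on each $C_t$.
The reflexive hulls $\cM_\pm$ of $\pi_*\cL^{\pm1}$ are the sheaves of sections of two dual orbifold line bundles, with characters $\phi_w$ and $\phi_w^{-1}$.
Put $\eta=c_1(\cM_+)$, so that $c_1(\cL)^2=\eta^2-w^2$.

The Riemann--Roch theorem on $\widetilde S$ and its orbifold version~\cite{Kaw79} on $S$ give
\begin{align*}
\chi(\cL)+\chi(\cL^{-1})&=2+\eta^2-w^2,\\
\chi(\cM_+)+\chi(\cM_-)&=2+\eta^2-\delta(-Y,\phi_w).
\end{align*}
For the second line we used that the real part of $(1-e^{i\alpha})^{-1}(1-e^{i\beta})^{-1}$ is $\frac14(1-\cot\frac\alpha2\cot\frac\beta2)$.
Let $\kappa_\pm$ be the length of $\cM_\pm/\pi_*\cL^{\pm1}$, and let $\rho_\pm$ be the length of $R^1\pi_*\cL^{\pm1}$.
By the Leray spectral sequence, $\chi(\cM_\pm)-\chi(\cL^{\pm1})=\kappa_\pm+\rho_\pm$. Hence
\begin{equation}\label{eq:local}
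w^2-\delta(-Y,\phi_w)=\kappa_++\kappa_-+\rho_++\rho_-.
\end{equation}

The nonzero entries of $w$ fall into $\mathrm{sc}(w)+1$ maximal blocks of constant sign.
To each block associate the smallest connected subcurve of $C$ containing the corresponding components.
The subcurves associated to negative blocks are pairwise disjoint; call their union $C_-$.
The fibres of $\pi$ have dimension at most one, so $R^1\pi_*\cL$ surjects onto $H^1(C_-,\cL)$. Therefore
\[
\rho_+\ge-\chi(\cL|_{C_-})=\sum_{w_t<0}|w_t|-\#\{\text{negative blocks}\}.
\]
The same argument applies to $\cL^{-1}$ and the positive blocks. Adding, we get $\rho_++\rho_-\ge\nu(w)-1$.

If $\phi_w$ is nontrivial, the lemma now follows from~\eqref{eq:reverse} and~\eqref{eq:local}.
If $\phi_w$ is trivial, then near $C$ we have $\cL\cong\mathcal O(D)$ for a nonzero divisor $D$ supported on $C$.
One of $\pm D$ has a negative coefficient, so the corresponding direct image is a proper ideal of $\mathcal O_S$.
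Thus $\kappa_++\kappa_-\ge1$, and~\eqref{eq:local} again gives the lemma.
\end{proof}

\section{Chains in the diagonal lattice}\label{s:lattice}

We begin with an elementary property of $\nu$.

\begin{lemma}\label{lem:signs}
Given nonzero vectors $c_1,\dots,c_k\in\Z^\ell$, there are signs $\varepsilon_j$ such that $\nu(\sum_j\varepsilon_jc_j)\ge k$.
Any one of the signs can be prescribed.
\end{lemma}

\begin{proof}
Write $\nu_t(w)=\nu(w_1,\dots,w_t)$ and $\nu_0=0$. Then
\[
\nu_t(w)-\nu_{t-1}(w)=|w_t+\theta|-|\theta|\ge0,
\]
where $\theta$ is half the sign of the last nonzero entry before $w_t$, and $\theta=0$ if there is no such entry.
Suppose that the first nonzero entry of $c$ is in position $t$.
Adding $\pm c$ to $w$ changes neither $\nu_{t-1}$ nor $\theta$, so $\nu_t(w\pm c)\ge\nu_t(w)+1$ for one of the two signs.

Order the $c_j$ so that the positions $t_j$ of their first nonzero entries are nondecreasing.
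We can then choose the signs one at a time so that $\nu_{t_j}(\varepsilon_1c_1+\dots+\varepsilon_jc_j)\ge j$ for every $j$.
This proves the first statement, and the second holds because $\nu(-w)=\nu(w)$.
\end{proof}

Let $\Z^N$ be the standard positive definite lattice, with orthonormal basis $e_1,\dots,e_N$.
Suppose that it contains $n$ mutually orthogonal chains $(\beta_{i,t})_t$, spanning lattices $\Lambda_1,\dots,\Lambda_n$.
Suppose also that $\Lambda=\bigoplus_i\Lambda_i$ is primitive, of corank $b$.
For $v\in\Z^N$ and $R\subset\{1,\dots,n\}$, set
\[
w_i(v)=(v\cdot\beta_{i,t})_t,\qquad \Lambda_R=\bigoplus_{i\in R}\Lambda_i,\qquad g_R(v)=\sum_{i\in R}\nu(w_i(v))-v^2.
\]
We write $g(v)$ when $R=\{1,\dots,n\}$.
Lemma~\ref{lem:nu}, applied with trivial characters, shows that
\begin{equation}\label{eq:gzero}
g_R(v)\le0\qquad\text{for all }v\in\Lambda_R.
\end{equation}

Call a pair of subsets $I\subset\{1,\dots,n\}$ and $J\subset\{1,\dots,N\}$ \emph{odd} if $\sum_{j\in J}e_j\cdot\beta_{i,1}$ is odd for every $i\in I$.

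\begin{lemma}\label{lem:step}
Let $(I,J)$ be odd, with $I\ne\emptyset$.
Then there are a nonempty set $R\subset I$, a set $J'\subset J$, and a vector $u$ supported on $J\setminus J'$, such that:
\begin{enumerate}[(i)]
\item $w_i(u)=0$ for $i\in I\setminus R$, and $w_i(e_j)=0$ for $i\in R$ and $j\in J'$;
\item the pair $(I\setminus R,J')$ is odd;
\item $g_R(u)\ge|R|-1$ and $u\notin\Lambda_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Oddness says that certain vectors in $(\Z/2)^I$, indexed by $J$, add up to $(1,\dots,1)$.
Some linearly independent subfamily has the same sum, so after shrinking $J$ we may assume that $|J|\le|I|$.

For $i\in I$ let $J_i=\{j\in J: w_i(e_j)\ne0\}$, which is nonempty.
By Lemma~\ref{lem:signs} there is a vector $u_i=\sum_{j\in J_i}\pm e_j$ with $g_{\{i\}}(u_i)\ge0$.
Suppose that $u_i\in\Lambda_i$ for every $i\in I$.
Then the $u_i$ are $|I|$ nonzero orthogonal vectors in $\Q^J$, so they span it.
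Since $\Lambda$ is primitive, it contains $e_j$ for each $j\in J$.
This is impossible, because $\Lambda$ has no unit vectors.
We can therefore choose $i_0\in I$ with $u_{i_0}\notin\Lambda_{i_0}$.

Start with $R=\{i_0\}$ and $u=u_{i_0}$.
We enlarge $R$ while preserving two properties: $u$ is a signed sum of all the $e_j$ with $j\in J_R:=\bigcup_{i\in R}J_i$, and $g_R(u)\ge|R|-1$.
Suppose that $w_i(u)\ne0$ for some $i\in I\setminus R$.
Apply Lemma~\ref{lem:signs} to $w_i(u)$ and the vectors $w_i(e_j)$ with $j\in J_i\setminus J_R$.
We obtain
\[
u'=u+\sum_{j\in J_i\setminus J_R}\pm e_j\qquad\text{with}\qquad\nu(w_i(u'))\ge1+|J_i\setminus J_R|.
\]
The new summands are orthogonal to $u$ and to the chains indexed by $R$. Hence $g_{R\cup\{i\}}(u')\ge g_R(u)+1$, and we replace $(R,u)$ with $(R\cup\{i\},u')$.

When no such $i$ remains, put $J'=J\setminus J_R$. Then (i) holds by construction.
For $i\in I\setminus R$ we have $\sum_{j\in J_R}e_j\cdot\beta_{i,1}\equiv u\cdot\beta_{i,1}=0\pmod 2$, which gives (ii).
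Finally, $u\notin\Lambda_R$ by the choice of $i_0$ if $|R|=1$, and by~\eqref{eq:gzero} if $|R|\ge2$.
\end{proof}

\begin{prop}\label{prop:lattice}
There is a vector $v\in\Z^N$ with $g(v)\ge n-b$.
\end{prop}

\begin{proof}
Since $\Lambda$ is primitive, the vectors $\beta_{i,1}$ are linearly independent modulo 2.
Thus there is an odd pair with $I=\{1,\dots,n\}$.
Applying Lemma~\ref{lem:step} repeatedly, we get a partition $R_1,\dots,R_k$ of $\{1,\dots,n\}$ and vectors $u_1,\dots,u_k$ with disjoint supports.
By (i), each $u_r$ is orthogonal to every chain not indexed by $R_r$.
So $v=\sum_r u_r$ satisfies
\[
g(v)=\sum_{r=1}^k g_{R_r}(u_r)\ge n-k.
\]

Write $u_r=\lambda_r+\xi_r$, with $\lambda_r\in\Lambda_{R_r}\otimes\Q$ and $\xi_r$ orthogonal to $\Lambda$.
The $u_r$ are mutually orthogonal, and so are the $\lambda_r$; hence so are the $\xi_r$.
By (iii) and primitivity, no $\xi_r$ is zero. Therefore $k\le b$.
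\end{proof}

\begin{prop}\label{prop:lower}
Let $M$ be as in Theorem~\ref{thm:count}, and positive definite.
Then $M$ carries a line bundle $L$ with $E(L)\ge n-b_2(M)$.
\end{prop}

\begin{proof}
Write $\de M=-\bigsqcup_i Y_i$, and glue in the plumbings $P_i$ to get a closed positive definite manifold $Z$ with $H_1(Z)=0$.
By Donaldson's theorem~\cite{Don}, $H_2(Z)\cong H^2(Z)$ is the standard lattice $\Z^N$.
The cokernel of $H^2(Z)\to\bigoplus_i H^2(P_i)$ injects into $H^3(M,\de M)\cong H_1(M)=0$.
So the chains of the $P_i$ span a primitive sublattice, and its corank is $b_2(M)$.

For $v\in\Z^N$ let $L_v$ be the line bundle on $M$ with first Chern class $v|_M$.
Then $v^2=c_1(L_v)^2+\sum_iw_i(v)^2$, and Lemma~\ref{lem:nu} gives
\begin{equation}\label{eq:Eg}
E(L_v)=\sum_i\big(\delta(Y_i,\phi_{w_i(v)})+w_i(v)^2\big)-v^2\ge g(v).
\end{equation}
Now apply Proposition~\ref{prop:lattice}.
\end{proof}

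\section{An index bound from gauge theory}\label{s:gauge}

In this section $X$ is a closed, connected, oriented 4-orbifold with isolated singular points and $b_1(X)=b^-(X)=0$, and $L$ is a Hermitian orbifold line bundle on $X$.
Near a singular point, all local computations take place in a uniformising chart.

Let $f\colon X\to[0,\infty)$ be a Morse function for which every singular point is a local maximum or minimum.
Around each critical point we fix an oriented chart in which
\[
f=\mathrm{const}+\tfrac12\sum_{j=1}^4\varepsilon_jx_j^2,\qquad\varepsilon_j=\pm1,
\]
with $\varepsilon_1=-1$ if the index is one.
We choose a metric on $X$ which is Euclidean in these charts.
Let $z_1,\dots,z_h$ be the critical points of index one.

\begin{prop}\label{prop:index}
We have $\ind(L)\le h$.
\end{prop}

The proof occupies the rest of the section.

\subsection{The equations}
For $a\in\Omega^1(L)$, let $\mu=\mu(a)=a\wedge\bar a$.
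This is an imaginary 2-form, with components $\mu_{jk}=a_j\bar a_k-a_k\bar a_j$, and it satisfies $\mu\wedge a=0$ and $\mu\wedge\mu=0$.
Given $s\ge1$, we consider the following equations for $a$ and a unitary connection $A$ on $L$:
\begin{equation}\label{eq:main}
F_A^-+\mu^-=0,\qquad d_A^+a=0,\qquad d_A^*(e^{-2sf}a)=0.
\end{equation}
Note that the first two equations involve opposite dualities.
The third can be written as $d_A^*a=-a(V)$, where $V=2s\nabla f$.
We also impose the $h$ complex-linear conditions
\begin{equation}\label{eq:points}
a_1(z_1)=\dots=a_1(z_h)=0,
\end{equation}
where $a=\sum_ja_j\,dx_j$ in the chosen charts.

\begin{lemma}\label{lem:energy}
If $(A,a)$ solves~\eqref{eq:main} and $G=F_A+\mu$, then
\[
\|G\|_{L^2}^2+2\|d_Aa\|_{L^2}^2=4\pi^2c_1(L)^2.
\]
\end{lemma}

\begin{proof}
Since $F_A$ is imaginary, $d(a\wedge\overline{d_Aa})=d_Aa\wedge\overline{d_Aa}+F_A\wedge\mu$.
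The form $d_Aa$ is anti-self-dual, so Stokes' theorem gives $\int F_A\wedge\mu=\|d_Aa\|^2$.
The form $G$ is imaginary and self-dual, and $\mu\wedge\mu=0$. Hence
\[
-\|G\|^2=\int G\wedge G=\int F_A\wedge F_A+2\int F_A\wedge\mu=-4\pi^2c_1(L)^2+2\|d_Aa\|^2.\qedhere
\]
\end{proof}

For a 2-form $F$, write $\iota_aF=\sum_{j,k}a_jF_{jk}\,dx_k$ in an orthonormal coframe.
The Weitzenb\"ock formula on $\Omega^1(L)$ is
\begin{equation}\label{eq:Weitz}
(d_Ad_A^*+d_A^*d_A)a=\nabla_A^*\nabla_Aa+\Ric(a)+\iota_aF_A.
\end{equation}
We have $*(F\wedge a)=\iota_a(*F)$ for every 2-form $F$.
For a solution of~\eqref{eq:main}, it follows that
\[
d_A^*d_Aa=*d_Ad_Aa=\iota_a(*F_A),\qquad \iota_a(F_A-*F_A)=-\iota_a(\mu-*\mu)=-\iota_a\mu.
\]
Thus~\eqref{eq:Weitz} becomes
\begin{equation}\label{eq:second}
\nabla_A^*\nabla_Aa+\Ric(a)-\iota_a\mu=-d_A(a(V)).
\end{equation}
The cubic term has a sign in each component separately:
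\begin{equation}\label{eq:cubic}
-\re\big((\iota_a\mu)_k\,\bar a_k\big)=\tfrac12\sum_j|\mu_{jk}|^2.
\end{equation}
In particular, for a constant $C_s$ independent of the solution,
\begin{equation}\label{eq:sub}
\tfrac12\Delta|a|^2\ge|\nabla_Aa|^2-C_s|a|\big(|a|+|\nabla_Aa|\big)\ge-(C_s+C_s^2)|a|^2.
\end{equation}

\subsection{Critical points of index one}
The next lemma turns the pointwise conditions~\eqref{eq:points} into integral estimates.
It requires no bound on the connection.
In the chart around $z_i$, write $a'=(a_2,a_3,a_4)$.

\begin{lemma}\label{lem:point}
There is a universal constant $r\in(0,1]$ with the following property.
For large $s$, every solution of~\eqref{eq:main} with $a_1(z_i)=0$ satisfies
\[
\int_B|a_1|^2\le11\int_B|a'|^2,
\]
where $B$ is the ball of radius $r/\sqrt s$ around $z_i$.
\end{lemma}

\begin{proof}
Pass to the coordinates $y=\sqrt s\,x$ and their Euclidean metric.
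For large $s$ the chart contains the unit ball.
There the equations~\eqref{eq:main} keep their form, with $V=2\sum_j\varepsilon_jy_j\de_j$.
Below, $C$ denotes universal constants.

Put $T_k=|\nabla_Aa_k|^2+\frac12\sum_j|\mu_{jk}|^2$ and $T'=T_2+T_3+T_4$.
By~\eqref{eq:second} and~\eqref{eq:cubic}, on the unit ball we have
\begin{equation}\label{eq:component}
\big|\tfrac12\Delta|a_k|^2-T_k\big|\le C|a|\big(|a|+|\nabla_Aa|\big).
\end{equation}
The last two equations of~\eqref{eq:main} read
\begin{align*}
\nabla_1a_1&=-\nabla_2a_2-\nabla_3a_3-\nabla_4a_4+a(V),&
\nabla_2a_1&=\nabla_1a_2+\nabla_3a_4-\nabla_4a_3,\\
\nabla_3a_1&=\nabla_1a_3+\nabla_4a_2-\nabla_2a_4,&
\nabla_4a_1&=\nabla_1a_4+\nabla_2a_3-\nabla_3a_2.
\end{align*}
So $|\nabla_Aa_1|^2\le4|\nabla_Aa'|^2+C|a|^2$.
Each term $|\mu_{j1}|^2$ of $T_1$ also occurs in $T_j$. Hence
\[
T_1\le4T'+C|a|^2\qquad\text{and}\qquad|\nabla_Aa|^2\le5T'+C|a|^2.
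\]
By~\eqref{eq:component}, the function $\varphi=5|a'|^2-|a_1|^2$ therefore satisfies
\[
\tfrac12\Delta\varphi\ge T'-C|a|\big(|a|+|\nabla_Aa|\big)\ge-C|a|^2.
\]

Let $\av$ denote the average over the ball $B_r$ of radius $r\le1$.
Green's formula gives
\[
\varphi(0)\le\av\varphi+C\int_{B_r}\frac{|a|^2}{|y|^2}.
\]
Summing~\eqref{eq:component} over $k$ shows that $\Delta|a|^2\ge-C|a|^2$.
By the mean value inequality~\cite[Theorem~9.20]{GT}, we have $|a|^2\le C\av|a|^2$ on $B_{r/2}$.
Splitting the last integral at $|y|=r/2$, we see that it is at most $Cr^2\av|a|^2$.
Since $a_1(0)=0$, we have $\varphi(0)\ge0$, and so
\[
0\le5\av|a'|^2-\av|a_1|^2+Cr^2\av|a|^2.
\]
It suffices to choose $r$ with $Cr^2\le\frac12$.
\end{proof}

\subsection{The a priori bound}

\begin{lemma}\label{lem:bound}
If $s$ is large enough, then $\sup_X|a|$ is bounded on the set of solutions of~\eqref{eq:main} and~\eqref{eq:points}.
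\end{lemma}

\begin{proof}
In this proof $c$ and $C$ are positive constants independent of $s$ and of the solution, and all norms are $L^2$ norms.
Let $H=2\Hess f-\Delta f$, viewed as an endomorphism of $T^*X$. For $\gamma\in\Omega^1(L)$ put
\[
\cQ(\gamma)=\int_X|\nabla_A\gamma|^2+s^2|\nabla f|^2|\gamma|^2+s\langle H\gamma,\gamma\rangle.
\]

We first bound $\cQ$ from above on $\alpha=e^{-sf}a$.
The operator $d_s=d_A+s\,df\wedge$ satisfies $d_s\alpha=e^{-sf}d_Aa$ and $d_s^*\alpha=0$.
On 1-forms, the anticommutator of $d_A$ and contraction with $\nabla f$ is $\nabla_{\nabla f}+\Hess f$, and the sum of this operator and its adjoint is $H$.
Expanding as in~\cite{Witten} and using~\eqref{eq:Weitz}, we find
\[
\|d_s\alpha\|^2+\|d_s^*\alpha\|^2=\cQ(\alpha)+\int_X\langle\Ric(\alpha),\alpha\rangle+\langle\iota_\alpha F_A,\alpha\rangle.
\]
Since $f\ge0$ and $F_A=G-\mu$, we have
\[
\langle\iota_\alpha F_A,\alpha\rangle=-e^{-2sf}\langle F_A,\mu\rangle=e^{-2sf}\big(|\mu|^2-\langle G,\mu\rangle\big)\ge-\tfrac14|G|^2.
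\]
Lemma~\ref{lem:energy} now gives
\begin{equation}\label{eq:upper}
\cQ(\alpha)\le2\pi^2c_1(L)^2+C\|\alpha\|^2.
\end{equation}

Next we bound $\cQ(\alpha)$ from below.
Fix smooth functions $\psi_m$ with $\sum_m\psi_m^2=1$, such that $\psi_0$ vanishes near the critical points, and each other $\psi_m$ is supported in one of the charts and equals 1 near its centre. Then
\begin{equation}\label{eq:IMS}
\cQ(\alpha)=\sum_m\cQ(\psi_m\alpha)-\int_X\sum_m|d\psi_m|^2|\alpha|^2.
\end{equation}
We claim that for large $s$ each $\gamma=\psi_m\alpha$ satisfies $\cQ(\gamma)\ge cs\|\gamma\|^2$.
For $m=0$ this follows from the term $s^2|\nabla f|^2$.

Consider a chart around a critical point of index $k$.
There $H$ multiplies the $j^{\rm th}$ component by $2\varepsilon_j-4+2k$.
The harmonic oscillator form
\[
q_s(u)=\int_{\R^4}|du|^2+(s^2|x|^2-4s)u^2
\]
is nonnegative, and Kato's inequality gives
\begin{equation}\label{eq:osc}
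\cQ(\gamma)\ge\sum_{j=1}^4\Big(q_s(|\gamma_j|)+2s(k+\varepsilon_j)\|\gamma_j\|^2\Big).
\end{equation}
If $k\ne1$ then $k+\varepsilon_j\ge1$ for all $j$, and the claim follows.

If $k=1$, then~\eqref{eq:osc} gives $\cQ(\gamma)\ge q_s(|\gamma_1|)+4s\|\gamma'\|^2$.
Let $B$ be the ball of Lemma~\ref{lem:point}.
The oscillator has discrete spectrum, and its kernel is spanned by a Gaussian, which does not vanish on $B$.
Therefore
\[
q_s(u)+s\int_Bu^2\ge cs\|u\|^2,
\]
and $c$ is independent of $s$ by scaling.
For large $s$ we have $\psi_m=1$ on $B$, and $e^{-2sf}$ varies on $B$ by a factor of at most $e^2$.
So Lemma~\ref{lem:point} gives $\int_B|\gamma_1|^2\le C\|\gamma'\|^2$. Hence
\[
cs\|\gamma_1\|^2\le q_s(|\gamma_1|)+Cs\|\gamma'\|^2\le C\cQ(\gamma).
\]
Together with $4s\|\gamma'\|^2\le\cQ(\gamma)$, this proves the claim.

Combining the claim with~\eqref{eq:upper} and~\eqref{eq:IMS}, we get $(cs-C)\|\alpha\|^2\le2\pi^2c_1(L)^2$.
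For a fixed large $s$, this bounds $a$ in $L^2$.
By~\eqref{eq:sub} and the mean value inequality, it also bounds $\sup_X|a|$.
\end{proof}

\subsection{Unbounded solutions}
We recall a standard form of the Borsuk--Ulam theorem.

\begin{lemma}\label{lem:BU}
Let $D$ be a Fredholm operator of positive index between real Hilbert spaces.
Let $K$ be a continuous odd map between the same spaces which takes bounded sets to precompact sets.
Then $D+K$ has a zero on every sphere $S$ centred at the origin.
\end{lemma}

\begin{proof}
The restriction of $D+K$ to $S$ is proper. If it has no zero, then its norm is at least some $\epsilon>0$.
Choose a finite-dimensional subspace $U$ of the target which contains $(\operatorname{im}D)^\perp$ and is within $\epsilon/2$ of every point of $K(S)$.
Let $\Pi$ be the orthogonal projection onto $U$.
Then $D+\Pi K$ is an odd map from $S\cap D^{-1}(U)$ to $U\setminus\{0\}$.
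Since $\dim D^{-1}(U)=\dim U+\ind D$, this contradicts the Borsuk--Ulam theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:index}]
Fix $s$ as in Lemma~\ref{lem:bound}.
Let $A_0$ be a connection on $L$ with harmonic curvature.
Since $b^-(X)=0$, we have $F_{A_0}^-=0$.
Since also $b_1(X)=0$, the operator $d^-$ is an isomorphism from imaginary coclosed 1-forms of Sobolev class $W^{4,2}$ to imaginary anti-self-dual forms of class $W^{3,2}$.

Recall that $W^{3,2}$ is an algebra which embeds in $C^0$.
For $a$ of class $W^{3,2}$, let $\theta(a)$ be the coclosed form with $d^-\theta(a)=-\mu(a)^-$.
Then $A=A_0+\theta(a)$ solves the first equation of~\eqref{eq:main}.
The other two equations and~\eqref{eq:points} say that
\[
\Phi(a)=\big(d_A^*a+a(V),\ d_A^+a,\ a_1(z_1),\dots,a_1(z_h)\big)
\]
vanishes.
As a map from $W^{3,2}$ to $W^{2,2}\oplus\mathbb C^h$, we have $\Phi=D+K$.
Here $D$ is linear and Fredholm, of complex index $\ind(L)-h$, and $K(a)$ is a pointwise bilinear expression in $\theta(a)$ and $a$.
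The map $K$ is continuous and odd.
It takes bounded sets to bounded subsets of $W^{3,2}$, which are precompact in $W^{2,2}$.

The zeros of $\Phi$ are smooth by elliptic regularity, and they are bounded in $L^\infty$ by Lemma~\ref{lem:bound}.
Fix $p>4$. On the zero set, the elliptic estimates bound first $\theta(a)$ and then $a$ in $W^{1,p}$.
Since $W^{k,p}$ is an algebra for $k\ge1$, repeating this step bounds $a$ in $W^{3,p}$.
So the zero set of $\Phi$ is bounded in $W^{3,2}$, and Lemma~\ref{lem:BU} shows that $\ind(L)-h\le0$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:CG}]
Choose a handle decomposition of $M$ with $h_1(M)$ handles of index 1.
Form $M'=M\#(\RP\times[0,1])$ by replacing a 0-handle of $M$ with a punctured $\RP\times[0,1]$.
The latter is a cobordism from $\RP$ to $\RP\sqcup S^3$ consisting of a single 3-handle.
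So $M'$ has a handle decomposition relative to $\RP\times\{0\}$ with $h_1(M)$ handles of index 1.

Let $X$ be the orbifold obtained by coning off $\de M'$.
The decomposition gives a Morse function on $X$ as in Section~\ref{s:gauge}, with $h=h_1(M)$.
One cone point is a local minimum and the others are local maxima.

Extend $L$ to a bundle $L'$ on $M'$ using the nontrivial line bundle on $\RP\times[0,1]$.
By~\eqref{eq:reverse} we have $E(L')=E(L)+1$.
Lemma~\ref{lem:index} and Proposition~\ref{prop:index} now give
\[
E(L)-b_2(M)=\ind(L')\le h_1(M).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We may orient $M$ so that it is positive definite.
For the bundle $L$ of Proposition~\ref{prop:lower}, Theorem~\ref{thm:CG} gives
\[
n-b_2(M)\le E(L)\le b_2(M)+h_1(M).
\]

For sharpness we use two simply-connected, positive definite manifolds with $b_2=1$.
The $6$-surgery on the right-handed trefoil is a sum of two lens spaces~\cite{Moser}.
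Adding a 3-handle to its trace gives a manifold $M_2$ with two boundary components and no 1-handles.
The constructions of~\cite[Section~6.1]{GO} give a manifold $M_3$ with three lens space boundary components, obtained from the product of a lens space and an interval by attaching a 2-handle and a 3-handle.
Such a product has a handle decomposition with one 1-handle, so $h_1(M_3)\le1$.

A connected sum is obtained from a boundary connected sum by attaching a 3-handle.
So the connected sum of $h$ copies of $M_3$ and $b-h$ copies of $M_2$ has $h_1\le h$.
It has $b_2=b$ and $2b+h$ boundary components, and the inequality forces $h_1=h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Kollar}]
The first statement is immediate.
For the second, let $B_1,\dots,B_n$ be the balls, $Z$ the ambient manifold, and $M$ the exterior.
We only need the known fact that $H_1(M)=0$ (compare~\cite{Owens}), whose proof we recall.

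By duality, $H_1(M)$ is the cokernel of $H^2(Z)\to\bigoplus_iH^2(B_i)$.
If $n=1$, then the cyclic group $H_1(\de B_1)$ surjects onto $H_1(B_1)\oplus H_1(M)$.
Every prime dividing its order also divides $|H_1(B_1)|$, so $H_1(M)=0$.
In general, it follows that each map $H^2(Z)\to H^2(B_i)$ is onto.
If a prime $p$ divides $|H^2(B_i)|$, then $B_i$ therefore contains a cycle generating $H_2(Z;\Z/p)$.
Any two such cycles intersect.
So the groups $H^2(B_i)$ have coprime orders, and $H^2(Z)$ surjects onto their sum.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:links} and~\ref{cor:Seifert}]
We may assume that $n\ge1$.
For Corollary~\ref{cor:links}, attach $n-1$ handles of index 3 to the trace of the surgery so as to separate the summands, and apply Theorem~\ref{thm:count}.

For Corollary~\ref{cor:Seifert}, remove neighbourhoods of the $n$ legs from the negative definite plumbing bounded by $Y$.
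What remains is a negative definite manifold $C$ with $b_2(C)=1$, namely the mapping cylinder of the Seifert fibration with its cone points removed.
It is built on $Y$ by attaching a 2-handle along a regular fibre and $n-1$ handles of index 3.
So $M=W\cup_Y(-C)$ is positive definite and has $n$ lens spaces as its boundary.
It satisfies $H_1(M)=0$, $b_2(M)=b_2(W)+1$, and $h_1(M)\le h_1(W)$, and Theorem~\ref{thm:count} applies.
For the last statement, take $W$ to be the trace of the surgery.
\end{proof}

\section{Examples and data}\label{s:data}

The bound in Corollary~\ref{cor:links} is attained by split unions of $6$-framed right-handed trefoils.
For Corollary~\ref{cor:Seifert}, recall that $(pq+rs)$-surgery on a sum $T(p,q)\#T(r,s)$ of positive torus knots is Seifert fibred with four singular fibres~\cite{KT}.
Attaching a 2-handle along a regular fibre turns its trace into the positive definite trace of the split union of the two knots, so the orientation is the one in the corollary.

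Theorem~\ref{thm:CG} often gives much more than Theorem~\ref{thm:count}.

\begin{example}\label{ex:Sylvester}
The vectors
\[(1,-1,0,0,0),\quad(1,1,-1,0,0),\quad(1,1,2,-1,0),\quad(1,1,2,6,-1)
\]
are orthogonal, have squares $2,3,7,43$, and span a primitive sublattice of $\Z^5$ of corank one.
Together with $-e_1$, they realise the star-shaped plumbing lattice of $\Sigma(2,3,7,43)$, with its sign reversed.
Donaldson's theorem therefore does not prevent this manifold from bounding a homology ball.
However, $v=(2,1,1,2,0)$ has $g(v)=1+2+3+17-10=13$.
By~\eqref{eq:Eg} and Theorem~\ref{thm:CG}, such a ball would need at least twelve 1-handles.
\end{example}

Let $B_{p,q}$ be the rational homology ball of~\cite{GO}, with boundary $L(p^2,pq-1)$, where $\gcd(p,q)\in\{1,2\}$.
Each of the triples embedded in $\CPb$ by the main theorem of~\cite{GO} has one member with $\gcd(p,q)=2$.
This cannot be avoided with an exterior that has at most one 1-handle.

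\begin{prop}\label{prop:triples}
For $i=1,2,3$, let $p_i>q_i>0$ be coprime.
If three rational homology balls with oriented boundaries $L(p_i^2,p_iq_i-1)$ embed disjointly in a homology $\CPb$, preserving orientations, then their exterior has $h_1\ge2$.
\end{prop}

\begin{proof}
Reverse the orientation, and use the notation of the proof of Proposition~\ref{prop:lower}.
The three chains have weights given by $p_i^2/(p_iq_i-1)$.
These strings are obtained from $[4]$ by repeatedly adding 1 to one end and appending a 2 to the other, so each has $\sum_t(a_t-3)=1$.
The sum of the vectors in such a chain of length $\ell$ has square $\ell+3$.
The three lengths add up to $N-1$, so $z=\sum_{i,t}\beta_{i,t}$ has $z^2=N+8$.

The $p_i$ are pairwise coprime by the proof of Corollary~\ref{cor:Kollar}, so one of the chains has length at least two.
Its first vector $\beta$ has $z\cdot\beta=\beta^2-1$.
Thus $z$ is not characteristic, and the number $o$ of its odd coordinates is less than $N$.

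Let $v$ have coordinates $\lfloor z_j/2\rfloor$.
We always have $\nu(w)\ge\sum_tw_t$, since $\mathrm{sc}(w)$ is at most twice the number of negative entries of $w$. Hence
\[
g(v)\ge v\cdot z-v^2=\frac{z^2-o}{4}>2.
\]
The result follows from~\eqref{eq:Eg} and Theorem~\ref{thm:CG}.
\end{proof}

Table~1 of~\cite{GO} lists 23 triples of lens spaces of order at most 256 which pass the earlier obstructions, but for which no embedding was found.
Proposition~\ref{prop:triples} applies to 19 of them.
None of these 19 can be realised with an exterior built from one of the lens spaces using only 2- and 3-handles, as the exteriors in~\cite[Section~6.1]{GO} are.
The four triples that the proposition does not cover are:
\begin{gather*}
\{L(9,4),\,L(25,11),\,L(49,18)\},\qquad\{L(9,4),\,L(25,11),\,L(121,71)\},\\
\{L(9,4),\,L(64,25),\,L(121,71)\},\qquad\{L(25,11),\,L(81,31),\,L(121,71)\}.
\end{gather*}

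The sharp examples in Theorem~\ref{thm:count} show that the term $h_1(M)$ cannot be dropped, even for simply-connected manifolds.
They suggest the following extension of Koll\'ar's conjecture to all ranks.

\begin{quest}
If the boundary of a simply-connected definite 4-manifold $M$ consists of $n$ lens spaces, is $n\le3b_2(M)$?
\end{quest}

\end{document}
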